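# Testable Learning of General Halfspaces with Discrete or Continuous Covariates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Efficient methods for fitting a linear classifier to arbitrarily mislabeled data rest on assumptions about the covariates that cannot be checked. We give a procedure that makes no such assumption but is allowed to abstain. Under every distribution, its probability of issuing a wrong label is $O(\mathrm{opt})+\varepsilon$, where $\mathrm{opt}$ is the error of the best halfspace with an arbitrary intercept. The region where it abstains has probability at most $\varepsilon$ simultaneously under the uniform distribution on the hypercube, the Gaussian distribution and all subgaussian distributions with a small-ball property. The running time is polynomial in the dimension and in $1/\varepsilon$.

As a consequence we obtain a fully polynomial tester-learner for general halfspaces with error $O(\mathrm{opt})+\varepsilon$ that accepts all of these distributions. This answers two questions of Diakonikolas, Kane, Liu and Zarifis, who obtained $\widetilde O(\sqrt{\mathrm{opt}})+\varepsilon$ for Gaussian covariates. The procedure reweights the cases by boosting. For each weighting it either finds a region on which it may abstain, or confines the troublesome directions to a subspace of logarithmic dimension that can be searched exhaustively.

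## 1. Introduction

Fitting a linear classifier when some cases are mislabeled is among the oldest tasks in statistical learning. In its agnostic form nothing is assumed about the labels, and a classifier is compared with the smallest error rate, opt, of any halfspace. For unrestricted covariates the task is intractable under average-case complexity assumptions (Daniely, 2016). For Gaussian covariates in $d$ dimensions, error $O(\mathrm{opt})+\varepsilon$ is attainable in time polynomial in $d$ and $1/\varepsilon$ (Awasthi, Balcan and Long, 2017; Diakonikolas, Kane and Stewart, 2018). Error $\mathrm{opt}+\varepsilon$ is not, under cryptographic assumptions (Diakonikolas, Kane and Ren, 2023).

A guarantee of this kind is of limited use to an analyst who cannot tell whether the covariates are Gaussian. Rubinfeld and Vasilyan (2023) therefore proposed *testable learning*. A tester-learner may reject the data. If it accepts, its classifier must be nearly optimal, whatever the true distribution, and it must accept when the distributional assumption holds. Moment matching gives such procedures with running time exponential in a power of $1/\varepsilon$ (Rubinfeld and Vasilyan, 2023; Gollakota, Klivans and Kothari, 2023). Fully polynomial procedures with error $O(\mathrm{opt})+\varepsilon$ are known for halfspaces through the origin and suitable continuous covariates (Diakonikolas et al., 2023; Gollakota et al., 2023a, 2023b).

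Both restrictions have been hard to remove. For halfspaces with an intercept, Diakonikolas, Kane, Liu and Zarifis (2024) obtained error $\widetilde O(\sqrt{\mathrm{opt}})+\varepsilon$ with a Gaussian target. They asked whether $O(\mathrm{opt})+\varepsilon$ is possible and whether other distributions can be handled. Binary covariates pose a further difficulty, since a single hyperplane may carry half of the probability. Even when the covariates are *known* to be uniform on the hypercube, the fully polynomial bounds in the literature are $O(\mathrm{opt}^c)+\varepsilon$ with $c\approx 1/25$ (Chandrasekaran et al., 2026) and $O(\mathrm{opt}\log^5(1/\mathrm{opt}))+\varepsilon$ (Diakonikolas, Iakovidis and Ma, 2026). We know of no fully polynomial tester-learner for the hypercube.

In this paper we remove both restrictions and attain error $O(\mathrm{opt})+\varepsilon$. We prove a stronger statement in which the procedure, instead of rejecting the whole sample, withholds its prediction on a region of the covariate space. The error guarantee holds for every distribution. The region is negligible under every member of a large reference class, and the procedure need not be told which member is of interest. Abstention has been used in a related way for covariate shift by Goldwasser et al. (2020) and Goel et al. (2024).

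Several ingredients come from earlier work. Noise-tolerant boosting with bounded weights is due to Servedio (2003), and Klivans, Long and Servedio (2009) combined it with outlier removal. Diakonikolas, Iakovidis and Ma (2026) use a small-ball property to find a subspace of logarithmic dimension, and they shrink the component of the target outside that subspace geometrically. Each of their rounds classifies part of the space and adds to the error. Our rounds also shrink this component, but they classify nothing, so their number affects only the running time. Finally, we compare subgaussian and Gaussian vectors inside a semidefinite relaxation, as do Diakonikolas, Hopkins, Pensia and Tiegel (2024).

Section 2 states the result and reduces it to the construction of a weak classifier. Section 3 describes two ways of finding a small subspace of exceptional directions. Section 4 uses them to build the weak classifier. Section 5 gives the consequences for testable learning and contaminated samples, and Section 6 discusses what remains open. The longest proof is in the Appendix.

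## 2. Classification with Abstention

Let $(x_i,y_i)$, $i=1,\dots,N$, be independent cases from an arbitrary distribution $D$ on $\mathbb R^d\times\{\pm1\}$. Put $p=d+1$, $\bar x=(x,1)\in\mathbb R^p$ and $z=y\bar x$. A halfspace is a function $\operatorname{sign}(w\cdot\bar x)$, with $\operatorname{sign}(0)=1$, and opt is the infimum of the error rates of halfspaces under $D$. We write $P_F$ for the orthogonal projection onto a subspace $F$, and $g$ for a standard Gaussian vector of the appropriate dimension.

Running times count arithmetic operations, with spectral decompositions and elementary functions treated as exact. All convex programs below are posed over bounded sets and need only be solved approximately. Until Section 5.3 the sampled covariates are rational numbers, and $b$ denotes their largest bit length.

### 2.1 Regular Distributions

Fix an integer $K\ge2$. We call a distribution $\mu$ on $\mathbb R^d$ *$K$-regular* if it meets the following conditions:

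**(C-1)** $E_\mu f(x)\le Ef(Kg)$ for every convex function $f$.

**(C-2)** $\mu(\|P_Fx\|^2\le j/K)\le Ke^{-j/K}$ for every subspace $F$ of every dimension $j\ge1$.

Van Handel (2025, Theorem 1.1) showed that a centered vector satisfying $\mu(|u\cdot x|>s)\le2e^{-s^2/2}$ for all unit $u$ and all $s\ge0$ satisfies (C-1) with an absolute constant $K$. Thus (C-1) says that $\mu$ is centered and subgaussian.

For vectors with identity covariance, (C-2) follows from subgaussian concentration of $\|P_Fx\|$ about $\sqrt j$. This holds for independent subgaussian coordinates (Rudelson and Vershynin, 2013, Theorem 2.1). It also holds whenever convex Lipschitz functions have subgaussian concentration, as they do under strongly log-concave laws. In particular, the standard Gaussian law and the uniform law on $\{\pm1\}^d$ are $K$-regular for an absolute constant $K$.

**Theorem 1.** *For each $K$ there are a constant $C$ and a randomized algorithm with the following property. Given $\varepsilon,\delta\in(0,1)$, it draws at most $(2d/\varepsilon)^C\log(2/\delta)$ cases from an arbitrary distribution $D$ and runs in time polynomial in this number and in $b$. It returns a set $\Omega\subset\mathbb R^d$ and a function $H$, both computable in polynomial time, such that:*

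*(i) for every sample, $\mu(\Omega)\le\varepsilon$ for all $K$-regular $\mu$;*

*(ii) with probability at least $1-\delta$,*
$$D\{x\notin\Omega,\ \operatorname{sign}H(x)\ne y\}\le C\,\mathrm{opt}+\varepsilon .$$

The classifier abstains on $\Omega$ and predicts $\operatorname{sign}H$ elsewhere.

Throughout, constants depend only on $K$, and $C$ may change from line to line. Set
$$k=\lceil C_0\log(2d/\varepsilon)\rceil,\qquad m=4Kk,\qquad t=4\lceil k^{2/3}\rceil,\qquad \kappa=2K^{3/2}.$$
The constant $C_0$ is chosen last. We may therefore assume that $k$ exceeds any given constant and that $d/\varepsilon\le e^{k/100}$. A cost of $e^{Ck}$ is polynomial in $d/\varepsilon$.

### 2.2 Atypical Sets

Call a set $S\subset\mathbb R^d$ *atypical* if $\mu(S)\le e^{-k}$ for every $K$-regular $\mu$. The region $\Omega$ will be a union of such sets. Condition (C-1) supplies them through the following bound.

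**Proposition 2.** *Let $A:\mathbb R^p\to\mathbb R^n$ be linear with $\|A\|\le2\sqrt K$, and let $f$ be even, convex and $L$-Lipschitz on $\mathbb R^n$. For every $K$-regular $\mu$,*
$$\mu\{f(A\bar x)>Ef(\kappa g)+2\kappa L\sqrt k\}\le e^{-2k}.$$

*Proof.* For $a>0$ the function $\phi=\exp(af\circ A)$ is even and convex. Let $g_0$ be a further standard normal variable. By (C-1), symmetry and Jensen's inequality,
$$E_\mu\phi(x,1)\le E\phi(Kg,1)=E\phi(Kg,\operatorname{sign}g_0)\le E\phi(Kg,Kg_0).$$
The last step uses $\operatorname{sign}g_0=\sqrt{\pi/2}\,E(g_0\mid\operatorname{sign}g_0)$ and $K\ge\sqrt{\pi/2}$. The covariance of $A(Kg,Kg_0)$ is at most $\kappa^2I$, so a further use of Jensen's inequality bounds the right side by $Ee^{af(\kappa g)}$. By Gaussian concentration this is at most $\exp\{aEf(\kappa g)+a^2\kappa^2L^2/2\}$. Chernoff's bound finishes the proof. ∎

In particular, $S_0=\{x:\|\bar x\|>\kappa(\sqrt p+2\sqrt k)\}$ is atypical, and
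$$\|A\bar x\|\le e^{k/16}\quad\text{whenever }x\notin S_0\text{ and }\|A\|\le2\sqrt K. \tag{1}$$

Condition (C-2) shows that
$$S_F=\{x:\|P_F\bar x\|^2\le2k\}\ \text{ is atypical whenever }F\subset\mathbb R^p,\ \dim F=m. \tag{2}$$
Indeed, $F$ contains a subspace of $\mathbb R^d\times\{0\}$ of dimension $m-1$, and $(m-1)/K\ge2k$. Hence $\mu(S_F)\le Ke^{-2k}\le e^{-k}$.

A *weighting* $\nu$ is a probability distribution on those sampled cases whose covariates lie outside $S_0$. A *witness* for $\nu$ is an atypical set $S$ with $\nu(S)\ge e^{-k/2}$. Every witness we construct, like $S_0$ itself, has the form
$$\{x:\Phi(A\bar x)>0\}\quad\text{or}\quad\{x:\Phi(A\bar x)\ge0\}. \tag{3}$$
Here $A$ is linear, and $\Phi$ is a polynomial either of degree at most 4 in at most $p$ variables or of degree at most $t$ in at most $k^2$ variables.

### 2.3 General Algorithm

The weak classifiers belong to the class
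$$\mathcal W=\{x\mapsto(1-\tanh^2(v\cdot\bar x))\tanh(a\cdot\bar x):\ v,a\in\mathbb R^p\}.$$
Sections 3 and 4 establish the following statement.

**Proposition 3.** *There are a constant $\eta>0$ and a randomized procedure, running in time polynomial in $N$, $b$ and $e^k$, which takes any weighting $\nu$ and returns one of:*

*(a) a witness of the form (3);*

*(b) a function $h\in\mathcal W$ with $E_\nu\,yh(x)\ge\eta^2/2$;*

*(c) a report that every halfspace has error greater than $\eta^2$ under $\nu$.*

*The probability of a false report (c) is at most $e^{-2k}$.*

The noise level $\eta^2$ does not depend on $d$ or $\varepsilon$, and this is what yields a constant approximation factor.

We boost with the rounded hinge loss that results from profiling out a quadratically penalized case-specific parameter (Lee, MacEachern and Jung, 2012, Section 4.3):
$$\ell(s)=\min_\gamma\{(1-s-\gamma)_++\gamma^2/2\},\qquad \psi(s)=-\ell'(s)=\min\{1,(1-s)_+\}.$$
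Its derivative is bounded and 1-Lipschitz, and $\ell(0)=1/2$. The algorithm is as follows.

1. Start with $H=0$ and $\Omega=S_0$.
2. Put $a_i=\mathbf 1(x_i\notin\Omega)\,\psi(y_iH(x_i))$ and $\bar a=N^{-1}\sum_i a_i$. If $\bar a\le\varepsilon/2$, stop.
3. Apply Proposition 3 to the weighting $\nu_i=a_i/(N\bar a)$.
   - In case (a), add the witness to $\Omega$ and return to Step 2.
   - In case (b), add $(\eta^2\bar a/2)h$ to $H$ and return to Step 2.
   - In case (c), stop.

*Proof of Theorem 1.* Consider the nonnegative quantity $N^{-1}\sum_{x_i\notin\Omega}\ell(y_iH(x_i))$. It starts at no more than $1/2$ and cannot increase in case (a). In case (b), write $s=\eta^2\bar a/2$ for the step size, so that $s\ge\eta^2\varepsilon/4$. Since $|h|\le1$, the quantity falls by at least
$$s\bar a\,E_\nu yh(x)-s^2/2\ge s^2/2.$$
The squared step sizes therefore sum to at most 1. It follows that case (b) occurs at most $16/(\eta^4\varepsilon^2)$ times, and that the step sizes sum to at most $4/(\eta^2\varepsilon)$.

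Because $a_i\le1$, each witness moves at least $N\bar ae^{-k/2}$ new cases into $\Omega$. Hence case (a) occurs at most $2e^{k/2}/\varepsilon$ times. This gives (i), since
$$\mu(\Omega)\le(1+2e^{k/2}/\varepsilon)e^{-k}\le\varepsilon .$$

There are at most $e^k$ calls in all, so with probability at least $1-e^{-k}$ no report is false. Let $\mathrm{opt}_N$ be the smallest sample error of a halfspace. A correct report (c) implies $\mathrm{opt}_N\ge\eta^2\bar a$, again because $a_i\le1$. At termination, then,
$$\bar a\le \mathrm{opt}_N/\eta^2+\varepsilon/2. \tag{4}$$

The number $\bar a$ is the sample mean of $\mathbf 1(x\notin\Omega)\psi(yH(x))$, and this function dominates the indicator of the event in (ii). We pass to its expectation by standard uniform convergence bounds (Vershynin, 2018, Chapter 8).

A set of the form (3) is defined by one polynomial inequality of degree at most $t+1$ in at most $e^k$ real parameters. Unions of at most $e^k$ such sets therefore have VC dimension at most $e^{Ck}$ (Goldberg and Jerrum, 1995). The functions $\tanh(v\cdot\bar x)$ have pseudo-dimension $p$, so Dudley's bound gives $\mathcal W$ Rademacher complexity at most $C\sqrt{p/N}$. By contraction and the bound on the step sizes, the functions $\psi(yH)$ have complexity at most $C\varepsilon^{-1}\sqrt{p/N}$. The complexity of a product of two classes bounded by one is at most a constant times the sum of their complexities.

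Take $N=\lceil e^{Ck}\rceil$ with $C$ large. With probability at least $1-e^{-k}$, all these sample means are within $\varepsilon/4$ of their expectations, and $\mathrm{opt}_N\le\mathrm{opt}+\eta^2\varepsilon/4$. Now (4) gives the bound in (ii), with failure probability at most $2e^{-k}$.

For general $\delta$, make $O(\log(2/\delta))$ independent runs with accuracy $\varepsilon/2$, and keep the run that issues the fewest wrong labels on a validation sample. Statement (i) holds for every run, so it is unaffected by the selection. ∎

## 3. Exceptional Subspaces

Fix a weighting $\nu$. In this section and the next, $E$ and the norms $\|\cdot\|_1$, $\|\cdot\|_2$ of functions refer to $\nu$.

Boosting can concentrate the weights on a small part of the sample, so $\nu$ need not resemble a regular distribution even when the sample does. We show that, unless a witness can be found, the departures that matter are confined to $O(k)$ dimensions.

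### 3.1 Sparse Directions

A linear score is vulnerable to mislabeling when a few cases account for most of its size. The first result finds a small subspace whose complement contains no such score.

**Proposition 4.** *There are a constant $\theta\in(0,1)$ and a procedure, running in time polynomial in $N$ and $e^k$, that returns either a witness of the form (3) or a subspace $V_0\subset\mathbb R^p$ with $\dim V_0\le Ck$ and*
$$\theta\|u\|\le\|u\cdot z\|_1\le\|u\cdot z\|_2\le\|u\|/\theta\qquad\text{for all }u\perp V_0. \tag{5}$$

The proof, given in the Appendix, has two main stages. A fourth-moment relaxation isolates $k^2$ directions, which are too many to search. They are few enough, however, to permit a relaxation of degree $2t$, and this reduces their number to $O(k)$.

### 3.2 Thin Directions

Fix $\beta\in(0,1/6]$ with $24K\beta\log(e/(2\beta))\le1/4$. Call a vector $w$ *thin* if
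$$\nu(|w\cdot z|>1)\le\beta .$$
For discrete covariates a thin vector can be arbitrarily long. The next result approximates a family of thin vectors by one small subspace, with an error that does not depend on their lengths. The exchange step resembles the construction of barycentric spanners by Awerbuch and Kleinberg (2008).

**Proposition 5.** *Suppose we are given finitely many centered ellipsoids, possibly degenerate, all of whose points are thin and have norm at most $R'$, where $R'\ge2$. In time polynomial in their number, $N$, $e^k$ and $\log R'$, one can find either a witness of the form (2) or a subspace of dimension at most $3m$ that lies within distance $12\sqrt K$ of every point of every ellipsoid.*

*Proof.* Put $\Delta=\sqrt{8K}$, $s=\lfloor6\beta m\rfloor$ and $n=2m+s\le3m$. Start with an empty list of vectors and repeat the following steps.

1. While some listed vector is within distance $\Delta$ of the span of the others, delete one such vector.
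2. If the list has $n$ members, stop.
3. Find the point of the ellipsoids farthest from the span of the list, by solving one eigenvalue problem per ellipsoid. If its distance is at most $4\Delta\le12\sqrt K$, return the span. Otherwise append the point.

When the list has $j$ members, divide the volume of the parallelepiped they span by $(2\Delta)^j$. This ratio starts at 1, at least doubles with each deletion or addition, and never exceeds $(R')^n$. So there are $O(n\log R')$ steps.

Suppose the process stops at Step 2 with $w_1,\dots,w_n$. Let $J$ be a set of $2m$ indices and let $\Gamma$ be the Gram matrix of the corresponding vectors. Each diagonal entry of $\Gamma^{-1}$ is the reciprocal squared distance from one vector to the span of the others, so $\operatorname{tr}\Gamma^{-1}<2m/\Delta^2$. Hence at least $m$ eigenvalues of $\Gamma$ are at least $\Delta^2/2=4K$. This gives a subspace $F(J)$ of dimension $m$ with
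$$\sum_{j\in J}w_jw_j^\top\succeq4K\,P_{F(J)} .$$
A case with $|w_j\cdot z|\le1$ for all $j\in J$ has $\|P_{F(J)}z\|^2\le 2m/(4K)=2k$, and so it lies in $S_{F(J)}$.

The expected number of indices $j\le n$ with $|w_j\cdot z|>1$ is at most $3\beta m$. With probability at least $1/2$ there are at most $s$ of them, and the case then lies in some $S_{F(J)}$. The number of choices of $J$ is
$$\binom ns\le\Big(\frac e{2\beta}\Big)^{6\beta m}\le e^{k/4}.$$
One of the sets $S_{F(J)}$ therefore has weight at least $e^{-k/4}/2\ge e^{-k/2}$. By (2) it is a witness, and enumeration finds it. ∎

## 4. Weak Classification

We now prove Proposition 3. Apply Proposition 4, and suppose that it returns $V_0$. The procedure then works in rounds, maintaining a subspace $V\supset V_0$ of dimension at most $\dim V_0+3m$. A round that finds neither a weak classifier nor a witness produces a new subspace, which halves our bound on the distance to the coefficient vector of any accurate halfspace.

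For any halfspace, a small increase of the intercept followed by rescaling gives a vector $w^*$ with $w^*\cdot z_i\ge1$ on all the cases that it classifies correctly. By the standard size bound for solutions of linear inequalities (Schrijver, 1986, Chapter 10), we may take $\|w^*\|\le R$, where $R\ge1$ and $\log R$ is a fixed polynomial in $d$ and $b$.

The constant $\eta\le1/4$ will be fixed in (10). Let $T$ be the least integer with $2^{T-1}\theta\eta\ge R$. The procedure makes at most $T$ rounds, starting from $V=V_0$.

### 4.1 A Single Round

*Step 1: a net.* We construct a finite set $\mathcal N\subset V$ such that each $v\in V$ with $\|v\|\le2R$ has a representative $\hat v\in\mathcal N$ satisfying
$$\|\tanh(\hat v\cdot z)-\tanh(v\cdot z)\|_2\le\eta^2. \tag{6}$$

Draw $C(k+\log T)$ cases from $\nu$. Since $\dim V\le Ck$, with probability at least $1-e^{-2k}/(2T)$ this subsample estimates $E\{\tanh(v\cdot z)-\tanh(v'\cdot z)\}^2$ to within $\eta^4/2$ for all $v,v'\in V$.

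Divide the real line into a constant number of intervals, on each of which $\tanh$ varies by at most $\eta^2/4$. For every assignment of intervals to the subsampled cases, seek $\hat v\in V$ with $\|\hat v\|\le 3R$ such that each $\hat v\cdot z_i$ is within $\eta^2/4$ of its interval. This convex program succeeds whenever some $v\in V$ with $\|v\|\le2R$ realizes the assignment. In that event the two functions in (6) differ by at most $\eta^2/2$ on the subsample, and (6) follows. The solutions found make up $\mathcal N$, and $|\mathcal N|\le(e^kT)^C$.

*Step 2: two tests.* For each $\hat v\in\mathcal N$ put
$$\hat\varphi=\tanh(\hat v\cdot z),\qquad c=P_{V^\perp}E\{(1-\hat\varphi^2)z\}.$$
If $E\hat\varphi>\eta^2$, return $h(x)=\tanh(\hat v\cdot\bar x)$. If $\|c\|>\eta/\theta$, put $a=\theta c/\|c\|$ and return
$$h(x)=(1-\tanh^2(\hat v\cdot\bar x))\tanh(\eta\,a\cdot\bar x).$$
The first choice clearly satisfies (b). For the second, (5) gives $\|a\cdot z\|_2\le1$, and the inequality $|s-\tanh s|\le s^2/2$ gives
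$$E\,yh(x)\ge\eta\theta\|c\|-\eta^2/2\ge\eta^2/2 .$$

*Step 3: median regression.* If no test succeeds, then for each $\hat v\in\mathcal N$ find $\hat u$ that minimizes, to within $\eta^2$,
$$\|\hat\varphi+u'\cdot z\|_1\quad\text{over }u'\perp V,\ \|u'\|\le\theta\eta .$$
Put $V(\hat v)=V+\operatorname{span}(\hat u)$.

*Step 4: a new subspace.* Draw a second subsample of $n'=C(k+\log T)$ cases from $\nu$, with $C$ large enough to allow a union bound over $\mathcal N$. With probability at least $1-e^{-2k}/(2T)$, it estimates $\nu(|w\cdot z|>s)$ to within $\beta/4$ for all $\hat v\in\mathcal N$, $w\in V(\hat v)$ and $s>0$. Put
$$\tau=240\eta^2/\beta,\qquad \sigma=\tau\sqrt{8/\beta},\qquad R'=5R/\sigma .$$
For each $\hat v$, and each set $I$ of at least $(1-\beta/2)n'$ subsampled cases, form the ellipsoid
$$\Big\{w\in V(\hat v):\ \frac4{\beta n'}\sum_{i\in I}(w\cdot z_i)^2+\frac{\|w\|^2}{R'^2}\le1\Big\}. \tag{7}$$
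A point of (7) has $|w\cdot z_i|>1$ for at most a fraction $\beta/4+\beta/2$ of the subsample, so it is thin. Apply Proposition 5 to these ellipsoids, of which there are at most $(e^kT)^C$. If it gives a witness, return the witness. If it gives a subspace, let $V'$ be the sum of that subspace and $V_0$, and use $V'$ in the next round.

If a subsample is inaccurate, the procedure of Proposition 5 may find neither object, and we then report (c). A set is returned only after its weight has been checked. Thus outputs (a) and (b) are always valid.

### 4.2 Contraction

Call $w$ *eligible* for $V$ if
$$\|w\|\le2R,\qquad \nu(w\cdot z\le0)\le\eta^2,\qquad \operatorname{dist}(w,V)\le\theta\eta .$$

**Proposition 6.** *Suppose that both subsamples are accurate and that the round ends with a subspace $V'$. If $\eta$ is a sufficiently small constant, every $w$ eligible for $V$ satisfies*
$$E|\tanh(w\cdot z)|\le6\eta^2\qquad\text{and}\qquad\operatorname{dist}(w,V')\le\theta\eta/2 .$$

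*Proof.* Write $w=v+u$ with $v\in V$ and $u\perp V$. By (5), $\|u\cdot z\|_2\le\eta$. Put $\varphi=\tanh(v\cdot z)$, and let $\hat v$ represent $v$ in the sense of (6).

The tests for $\hat v$ failed. Therefore $E\varphi\le2\eta^2$, and
$$E\{(1-\varphi^2)\,u\cdot z\}\le c\cdot u+2\|\varphi-\hat\varphi\|_2\|u\cdot z\|_2\le\eta^2+2\eta^3 .$$
Since $|\tanh''|\le1$, Taylor's formula gives
$$E\tanh(w\cdot z)\le E\varphi+E\{(1-\varphi^2)\,u\cdot z\}+\eta^2/2\le4\eta^2 .$$
The negative part of $\tanh(w\cdot z)$ has mean at most $\eta^2$, which proves the first assertion. As $\min(|s|,2)\le3|\tanh s|$, we also have
$$E\min(|w\cdot z|,2)\le18\eta^2. \tag{8}$$

Thus $v\cdot z$ nearly cancels $u\cdot z$, and the regression in Step 3 recovers $u$. Indeed,
$$|\varphi+u\cdot z|\le|\tanh(w\cdot z-u\cdot z)-\tanh(-u\cdot z)|+|u\cdot z-\tanh(u\cdot z)|\le\min(|w\cdot z|,2)+\tfrac12(u\cdot z)^2 .$$
Together with (6) and (8), this gives $\|\hat\varphi+u\cdot z\|_1\le20\eta^2$. Hence $\|\hat\varphi+\hat u\cdot z\|_1\le21\eta^2$, and $\|(u-\hat u)\cdot z\|_1\le41\eta^2$. Put $w'=v+\hat u\in V(\hat v)$. By (5) and (8),
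$$\|w-w'\|\le41\eta^2/\theta,\qquad E\min(|w'\cdot z|,2)\le60\eta^2. \tag{9}$$

Take $\eta$ small enough that $\tau\le\sigma\le1$. Markov's inequality gives $\nu(|w'\cdot z|>\tau)\le\beta/4$. So the set $I$ of subsampled cases with $|w'\cdot z_i|\le\tau$ has at least $(1-\beta/2)n'$ members. For this $I$ and the vector $w'/\sigma$, the first term in (7) is at most $1/2$. The second is at most $9/25$, since $\|w'\|\le3R$. Hence $w'/\sigma$ belongs to one of the ellipsoids, and Proposition 5 and (9) yield
$$\operatorname{dist}(w,V')\le41\eta^2/\theta+12\sqrt K\,\sigma\le\theta\eta/2. \tag{10}$$
The middle expression is $\eta^2$ times a constant that does not involve $\eta$. The last inequality therefore holds for small $\eta$, and we fix $\eta$ accordingly. ∎

### 4.3 Termination

If all $T$ rounds end with a new subspace, the procedure reports (c). With probability at least $1-e^{-2k}$ every subsample is accurate. We show that the report is then correct.

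Suppose instead that some halfspace has error at most $\eta^2$ under $\nu$. Take $w^*$ for this halfspace as above, and put
$$w_j=2^{j-1}\theta\eta\,w^*/R,\qquad j=1,\dots,T.$$
All these vectors have norm at most $2R$, and $w_1$ is eligible for $V_0$ because $\|w_1\|\le\theta\eta$. By Proposition 6 and induction, $w_j$ is eligible in round $j$.

In the last round, $w_T\cdot z\ge1$ with probability at least $1-\eta^2$. Hence
$$E|\tanh(w_T\cdot z)|\ge(1-\eta^2)\tanh1>6\eta^2,$$
contrary to Proposition 6. Each round takes time polynomial in $N$, $b$, $e^k$ and $T$, and $T$ is polynomial in $d$ and $b$. This proves Proposition 3.

## 5. Applications

### 5.1 Testable Learning

The probability of abstention can be estimated from unlabeled cases, and this estimate serves as the test. The test tolerates both contamination and bounded reweighting of a regular law.

**Theorem 7.** *Fix $K$, and let $\rho\in[0,1)$, $\Lambda\ge1$ and $\varepsilon,\delta\in(0,1)$. There is an algorithm, running in time polynomial in $d$, $b$, $\Lambda$, $1/\varepsilon$ and $\log(1/\delta)$, that either rejects or returns a classifier, with the following properties.*

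*(i) For every $D$, the probability that it returns a classifier with error greater than $C\,\mathrm{opt}+\rho+\varepsilon$ is at most $\delta$. Here $C$ depends only on $K$.*

*(ii) Suppose the covariate law is within total variation distance $\rho$ of a law having density at most $\Lambda$ with respect to some $K$-regular distribution. Then the algorithm rejects with probability at most $\delta$.*

*Proof.* Apply Theorem 1 with parameters $\varepsilon/(4\Lambda)$ and $\delta/2$. From fresh cases, estimate $D(x\in\Omega)$ to within $\varepsilon/8$, with failure probability at most $\delta/2$. Return $\operatorname{sign}H$ if the estimate is at most $\rho+3\varepsilon/8$, and reject otherwise.

If the estimate is accurate, acceptance implies $D(x\in\Omega)\le\rho+\varepsilon/2$, and (i) follows from Theorem 1(ii). Under the hypothesis of (ii), Theorem 1(i) gives $D(x\in\Omega)\le\rho+\varepsilon/4$, so an accurate estimate leads to acceptance. ∎

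With $\rho=0$ and $\Lambda=1$, this is a single tester-learner for general halfspaces, with error $O(\mathrm{opt})+\varepsilon$, that accepts every $K$-regular distribution, including the uniform distribution on the hypercube. With $\Lambda=d^a$ for fixed $a$, it accepts every distribution on $\{\pm1\}^d$ whose min-entropy is at least $d-a\log_2d$.

### 5.2 Contaminated Samples

Suppose that the clean covariates are $K$-regular, and that an adversary inspects the sample and replaces a fraction $\rho$ of the cases. Run the algorithm of Section 2.3 once on the altered sample.

Inequality (4) does not depend on how the sample was generated. The replacement changes $\mathrm{opt}_N$ by at most $\rho$, and it changes the sample mean of $\mathbf 1(x\notin\Omega)\psi(yH(x))$ by at most $\rho$. Uniform convergence on the clean sample, together with Theorem 1(i), then shows that $\operatorname{sign}H$ has error at most
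$$C(\mathrm{opt}+\rho)+2\varepsilon$$
under the clean distribution, with probability at least $1-2e^{-k}$. The algorithm does not need to know $\rho$.

### 5.3 Unrounded Gaussian Covariates

Results for Gaussian covariates are usually stated for exact real data, with no bit length $b$. To cover that setting, add a third condition to the definition of regularity:

**(C-3)** $\mu(|w\cdot\bar x|\le1)\le K/\|w\|$ for all nonzero $w\in\mathbb R^p$.

The standard Gaussian law satisfies (C-3) when $K\ge3$. To see this, take $\|w\|\ge3$. Either $w\cdot\bar x$ has standard deviation at least $\|w\|/2$, or its mean is at distance at least $\|w\|/2$ from $[-1,1]$. In both cases its density on $[-1,1]$ is at most $1/\|w\|$.

Under (C-3), the slab $\{x:|w\cdot\bar x|\le1\}$ is atypical whenever $\|w\|\ge Ke^k$. If $w$ is also thin, the slab is a witness of the form (3). Run the procedure of Section 4 with $R=e^{2k}$. In Step 4, if an ellipsoid (7) contains a vector of norm at least $Ke^k$, check the weight of its slab and return it.

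Suppose that some halfspace has error at most $\eta^2$ under $\nu$. Choose $w^*$ of norm exactly $R$, with $w^*\cdot z_i>0$ on the correctly classified cases. The induction of Section 4.3 is unchanged. If Step 4 of round $T$ is reached, the proof of Proposition 6 exhibits a point $w'/\sigma$ of an ellipsoid with norm at least $\|w_T\|-1\ge R-1\ge Ke^k$. A witness is therefore returned, and no false report is made.

Consequently, for the class defined by (C-1)–(C-3), Theorems 1 and 7 hold for arbitrary real covariates, with no dependence on $b$. This gives error $O(\mathrm{opt})+\varepsilon$ in the setting of Diakonikolas, Kane, Liu and Zarifis (2024).

## 6. Discussion

The procedure separates two roles that a distributional assumption usually plays. The accuracy of the predictions is certified from the data, by (4). The assumption serves only to show that predictions are rarely withheld. This is why one classifier serves a whole class of reference distributions, and why tolerance to contamination requires no change in the algorithm.

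We have not tried to reduce the approximation factor or the exponent of the running time. Both are large, and the result should be read as a statement about computational complexity.

Two questions remain. First, the classifier $\operatorname{sign}H$ is not a halfspace, and we do not know whether a halfspace with error $O(\mathrm{opt})+\varepsilon$ can be found on the hypercube in fully polynomial time. Second, condition (C-1) excludes log-concave laws with exponential tails. Our proof needs projections to be of order $\sqrt k$ outside an atypical set, since this keeps the degree of the second relaxation small. Heavier tails would call for a different argument at that step.

## Appendix

**Proof of Proposition 4.** We first record some facts about the sum-of-squares relaxation; see Barak et al. (2012) for background.

A *pseudo-expectation* of even degree $e_0$ on the unit sphere of $\mathbb R^n$ is a linear functional $\widetilde E$ on polynomials in $u$ of degree at most $e_0$. It satisfies $\widetilde E1=1$, $\widetilde EQ^2\ge0$ and $\widetilde E\{(\|u\|^2-1)Q\}=0$ whenever these expressions are defined. Such functionals form a compact convex set that contains evaluation at each unit vector, and they obey the Cauchy–Schwarz inequality. Write
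$$M=\widetilde E\,uu^\top,\qquad\lambda=\|M\|\le\operatorname{tr}M=1 .$$

A nonnegative univariate polynomial is a sum of squares. Hence inequalities between univariate polynomials of degree at most $e_0$, evaluated at $u\cdot x$, are preserved by $\widetilde E$. Likewise, if such a polynomial $Q$ is convex, then $x\mapsto\widetilde EQ(u\cdot x)$ is convex, because its second derivative in direction $h$ is $\widetilde E\{Q''(u\cdot x)(u\cdot h)^2\}\ge0$. Moreover $E_gQ(u\cdot g)$ is a polynomial in $\|u\|^2$, so
$$E_g\widetilde EQ(u\cdot g)=EQ(g_1), \tag{11}$$
where $g_1$ is standard normal.

For even $s\le e_0$, it follows that $|x|_s=\{\widetilde E(u\cdot x)^s\}^{1/s}$ is a seminorm. Since $\|x\|^2\|u\|^2-(u\cdot x)^2$ is a sum of squares, $|x|_s^s\le\|x\|^{s-2}x^\top Mx$. Therefore
$$|x|_s\le\lambda^{1/s}\|x\|,\qquad E|g|_s\le(Eg_1^s)^{1/s}\le\sqrt s. \tag{12}$$

We use the following dichotomy twice. Given a polynomial $G$ of degree at most $e_0$ and numbers $\alpha,r>0$, one can find either
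$$\text{a pseudo-expectation with }\widetilde EG>\alpha(1+r\lambda), \tag{13}$$
or
$$\text{a subspace }W\text{ with }\dim W\le r\text{ and }G(u)\le3\alpha\text{ for all unit }u\perp W. \tag{14}$$
To see this, consider the bilinear game with payoff $\widetilde EG-\alpha\operatorname{tr}(BM)$, in which the minimizer chooses $B\succeq0$ with $\operatorname{tr}B\le r$. Semidefinite programming finds a pair $(\widetilde E,B)$ with duality gap at most $\alpha$. The best response to $\widetilde E$ has payoff $\widetilde EG-\alpha r\lambda$. So if (13) fails, then $G(u)\le2\alpha+\alpha u^\top Bu$ for every unit $u$. The eigenvectors of $B$ with eigenvalue greater than 1 then span a subspace satisfying (14).

We take either $e_0=4$ and $n\le p$, or $e_0=2t$ and $n\le k^2$. In both cases $(n+1)^{e_0}\le e^k$, so the computation is within the stated time. In what follows the procedure stops as soon as it finds a witness, and a stage whose ambient space is $\{0\}$ is skipped.

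*Second moments.* Let $\Sigma=E_\nu zz^\top$. Suppose that $m$ of its eigenvalues are below $1/(4K)$, and let $F$ be the span of their eigenvectors. Then $E_\nu\|P_Fz\|^2<k$, so $\nu(S_F)\ge1/2$ and $S_F$ is a witness.

Suppose next that $k$ eigenvalues exceed $10\kappa^2$, with eigenvectors spanning $F$. By Proposition 2 the set $\{\|P_F\bar x\|>3\kappa\sqrt k\}$ is atypical. It is a witness, since otherwise (1) would give $E_\nu\|P_Fz\|^2\le9\kappa^2k+1\le10\kappa^2k$.

In the remaining case, the eigenvectors with eigenvalues in $[1/(4K),10\kappa^2]$ span a subspace $U$ of codimension at most $m+k$. Let $A_1=\Sigma^{-1/2}P_U$, with the inverse taken on $U$, and put $\zeta=A_1z$. Then $\|A_1\|\le2\sqrt K$, and $E_\nu\zeta\zeta^\top$ is the identity on $U$.

*Fourth moments.* Apply the dichotomy on $U$ with
$$G(u)=E_\nu(u\cdot\zeta)^4,\qquad e_0=4,\qquad\alpha=129\kappa^4,\qquad r=k^2 .$$
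Suppose it gives (13). By (12) and Proposition 2, the set
$$\{x:|A_1\bar x|_4>2\kappa(1+\lambda^{1/4}\sqrt k)\}$$
is atypical. It is a witness, since otherwise (1) would give
$$\widetilde EG=E_\nu|\zeta|_4^4\le128\kappa^4(1+k^2\lambda)+e^{-k/2}e^{k/4}\le\alpha(1+r\lambda).$$
We may therefore assume (14). That is, we have $U_1\subset U$ with $\dim U_1\le k^2$ and
$$E_\nu(u\cdot\zeta)^4\le387\kappa^4\|u\|^4\qquad\text{for }u\in U,\ u\perp U_1. \tag{15}$$

*Higher degree on $U_1$.* Put $A_2=P_{U_1}A_1$ and $\xi=A_2z$. The set $\{\|A_2\bar x\|>k^2\}$ is atypical by Proposition 2, since $\kappa(k+2\sqrt k)\le k^2$. Unless it is a witness, (1) gives
$$E_\nu\{\|\xi\|^2\mathbf 1(\|\xi\|>k^2)\}\le1/4. \tag{16}$$

Let $c_j$ be the Taylor polynomial of the cosine of degree $j$. Since $t$ is a multiple of 4, we have $c_{t-2}\le\cos\le c_t$ on the real line. For a constant $L\ge1$, define the even polynomial
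$$q(s)=s^2-2L^2\{1-c_t(s/L)\}.$$
It is convex because $q''(s)=2-2c_{t-2}(s/L)\ge0$, and it is nonnegative because $q(0)=q'(0)=0$. It also satisfies
$$s^2-2L|s|\le q(s)\le L^{-2}\Big(s^4+\frac{2s^t}{t!}\Big),\qquad q'(s)^2\le32s^2+\frac{8s^{2t}}{(t!)^2}. \tag{17}$$
These three bounds follow, respectively, from
$$1-\cos s\le|s|,\qquad c_t(s)\le1-\frac{s^2}2+\frac{s^4}{24}+\frac{s^t}{t!},\qquad |c_t'(s)|\le|s|+\frac{s^t}{t!}.$$
As $s^t/t!\le e^{|s|}$, we can fix $L$, independently of $k$, so that $Eq(\kappa g_1)\le1/24$.

Apply the dichotomy on $U_1$ with
$$G(u)=E_\nu\{q(u\cdot\xi)\mathbf 1(\|\xi\|\le k^2)\},\qquad e_0=2t,\qquad\alpha=1/6,\qquad r=6C_1k,$$
where $C_1$ is the constant in (19) below. Suppose it gives (13), and put $\Phi(v)=\widetilde Eq(u\cdot v)$ for $v\in U_1$. This is a nonnegative, even, convex polynomial of degree at most $t$. By the Cauchy–Schwarz inequality, (17) and $t!\ge(t/e)^t$,
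$$\|\nabla\Phi(v)\|^2\le\lambda\,\widetilde Eq'(u\cdot v)^2\le\lambda\{32|v|_2^2+8(e|v|_{2t}/t)^{2t}\}. \tag{18}$$

Proposition 2 does not apply directly to $\Phi$, which is not Lipschitz. We linearize it where its slope is large by profiling out a shift with a norm penalty:
$$\Phi_\omega(v)=\inf_\gamma\{\Phi(v-\gamma)+\omega\|\gamma\|\},\qquad\omega=9\kappa\sqrt\lambda\,(1+2\sqrt{k\lambda}).$$
The function $\Phi_\omega$ is even, convex and $\omega$-Lipschitz, and it is at most $\Phi$. By convexity it equals $\Phi$ wherever $\|\nabla\Phi\|\le\omega$. By (11), $E\Phi_\omega(\kappa g)\le Eq(\kappa g_1)\le1/24$.

Apply Proposition 2 to $|\cdot|_2$, $|\cdot|_{2t}$ and $\Phi_\omega$. Under any regular $\mu$, with probability at least $1-3e^{-2k}$, the vector $v=A_2\bar x$ satisfies
$$|v|_2\le\kappa(1+2\sqrt{k\lambda}),\qquad |v|_{2t}\le\kappa(\sqrt{2t}+2\sqrt k)\le t/e,\qquad\Phi_\omega(v)\le\tfrac1{24}+2\kappa\omega\sqrt k .$$
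The first two bounds and (18) give $\|\nabla\Phi(v)\|\le\omega$. Hence
$$\Phi(v)=\Phi_\omega(v)\le\tfrac1{24}+18\kappa^2(\sqrt{k\lambda}+2k\lambda)\le\tfrac1{12}+C_1k\lambda \tag{19}$$
for a constant $C_1$.

The set $\{x:\Phi(A_2\bar x)>1/12+C_1k\lambda\}$ is therefore atypical. By (12) and (17), $\Phi(v)\le3k^{2t}$ when $\|v\|\le k^2$. If the set were not a witness, we would have
$$\widetilde EG\le\tfrac1{12}+C_1k\lambda+3k^{2t}e^{-k/2}\le\tfrac16+C_1k\lambda,$$
because $t\log k=o(k)$. This contradicts (13).

We may thus assume (14), so that $G\le1/2$ on the unit vectors of $U_1$ orthogonal to some $W\subset U_1$ with $\dim W\le6C_1k$. For such a vector, (16) and the lower bound in (17) give $3/4\le1/2+2L\,E_\nu|u\cdot\xi|$. Hence
$$E_\nu|u\cdot\zeta|\ge\|u\|/(8L)\qquad\text{for }u\in U_1,\ u\perp W. \tag{20}$$

*Combining the stages.* Let $u\in U$ be a unit vector orthogonal to $W$, and put $a=E_\nu|u\cdot\zeta|$. Write $u=u_1+u_2$ with $u_1\in U_1$ and $u_2\perp U_1$. Then $u_1\perp W$.

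Interpolation between $L_1(\nu)$ and $L_2(\nu)$ gives $\|u\cdot\zeta\|_{4/3}\le\sqrt a$. By Hölder's inequality and (15),
$$\|u_2\|^2=E_\nu(u\cdot\zeta)(u_2\cdot\zeta)\le5\kappa\sqrt a\,\|u_2\|,$$
so $\|u_2\|\le5\kappa\sqrt a$. Now (20) yields
$$\frac{1-5\kappa\sqrt a}{8L}\le\frac{\|u_1\|}{8L}\le E_\nu|u_1\cdot\zeta|\le a+5\kappa\sqrt a .$$
It follows that $a$ is bounded below by a positive constant.

Finally, let $V_0$ be the orthogonal complement in $\mathbb R^p$ of $\{A_1^\top u:u\in U,\ u\perp W\}$. Its dimension is at most $m+k+6C_1k$. For $w=A_1^\top u$ we have $w\cdot z=u\cdot\zeta$ and $\|w\cdot z\|_2=\|u\|$, while
$$\|u\|/(\sqrt{10}\,\kappa)\le\|w\|\le2\sqrt K\|u\| .$$
This gives (5) for a suitable constant $\theta$. ∎

## References

Awasthi, P., Balcan, M.-F. and Long, P. M. (2017). The power of localization for efficiently learning linear separators with noise. *J. ACM* **63**.

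Awerbuch, B. and Kleinberg, R. (2008). Online linear optimization and adaptive routing. *J. Comput. System Sci.* **74** 97–114.

Barak, B., Brandão, F., Harrow, A., Kelner, J., Steurer, D. and Zhou, Y. (2012). Hypercontractivity, sum-of-squares proofs, and their applications. *STOC*.

Chandrasekaran, G., Klivans, A. R., Stavropoulos, K. and Vasilyan, A. (2026). A fully polynomial-time algorithm for robustly learning halfspaces over the hypercube.

Daniely, A. (2016). Complexity theoretic limitations on learning halfspaces. *STOC*.

Diakonikolas, I., Hopkins, S. B., Pensia, A. and Tiegel, S. (2024). SoS certifiability of subgaussian distributions and its algorithmic applications. arXiv:2410.21194.

Diakonikolas, I., Iakovidis, G. and Ma, M. (2026). Near-optimal robust learning of halfspaces over the hypercube. arXiv:2612.31815.

Diakonikolas, I., Kane, D. M., Kontonis, V., Liu, S. and Zarifis, N. (2023). Efficient testable learning of halfspaces with adversarial label noise. arXiv:2303.05485.

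Diakonikolas, I., Kane, D. M., Liu, S. and Zarifis, N. (2024). Efficient testable learning of general halfspaces with adversarial label noise. *COLT*. arXiv:2408.17165.

Diakonikolas, I., Kane, D. M. and Ren, L. (2023). Near-optimal cryptographic hardness of agnostically learning halfspaces and ReLU regression under Gaussian marginals. *ICML*.

Diakonikolas, I., Kane, D. M. and Stewart, A. (2018). Learning geometric concepts with nasty noise. *STOC*.

Goel, S., Shetty, A., Stavropoulos, K. and Vasilyan, A. (2024). Tolerant algorithms for learning with arbitrary covariate shift. *NeurIPS*.

Goldberg, P. W. and Jerrum, M. R. (1995). Bounding the Vapnik–Chervonenkis dimension of concept classes parameterized by real numbers. *Machine Learning* **18** 131–148.

Goldwasser, S., Kalai, A. T., Kalai, Y. T. and Montasser, O. (2020). Beyond perturbations: Learning guarantees with arbitrary adversarial test examples. *NeurIPS*.

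Gollakota, A., Klivans, A. R. and Kothari, P. K. (2023). A moment-matching approach to testable learning and a new characterization of Rademacher complexity. *STOC*.

Gollakota, A., Klivans, A. R., Stavropoulos, K. and Vasilyan, A. (2023a). An efficient tester-learner for halfspaces. arXiv:2302.14853.

Gollakota, A., Klivans, A. R., Stavropoulos, K. and Vasilyan, A. (2023b). Tester-learners for halfspaces: Universal algorithms. arXiv:2305.11765.

Klivans, A. R., Long, P. M. and Servedio, R. A. (2009). Learning halfspaces with malicious noise. *J. Mach. Learn. Res.* **10** 2715–2740.

Lee, Y., MacEachern, S. N. and Jung, Y. (2012). Regularization of case-specific parameters for robustness and efficiency. *Statist. Sci.* **27** 350–372.

Rubinfeld, R. and Vasilyan, A. (2023). Testing distributional assumptions of learning algorithms. *STOC*.

Rudelson, M. and Vershynin, R. (2013). Hanson–Wright inequality and sub-Gaussian concentration. *Electron. Commun. Probab.* **18**.

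Schrijver, A. (1986). *Theory of Linear and Integer Programming*. Wiley.

Servedio, R. A. (2003). Smooth boosting and learning with malicious noise. *J. Mach. Learn. Res.* **4** 633–648.

van Handel, R. (2025). On the subgaussian comparison theorem. arXiv:2512.18588.

Vershynin, R. (2018). *High-Dimensional Probability*. Cambridge Univ. Press.
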